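\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\g}{\mathfrak g}
\newcommand{\Bl}{\mathfrak B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\qed}{\hfill\rule{1ex}{1ex}\medskip}
\newcommand{\proof}{\noindent\emph{Proof}: }
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}

\title{The Continuum Limit of Four-Dimensional SU(N) Yang-Mills Theory for Large Finite N}
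\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Wilson's lattice gauge theory in four dimensions has a continuum limit for the gauge group $SU(N)$, for every sufficiently large finite $N$. On arbitrarily large tori the distributions of all block averages of the gauge field converge in total variation. The limit measures and their infinite volume limit points are gauge invariant, reflection positive and asymptotically free. The result is nonperturbative, and no restriction is imposed on the size of the field. We do not prove rotation invariance or a mass gap.
\end{abstract}

\section{Introduction}

The renormalization group was designed to give a meaning to functional integrals, of which the perturbation series is only an expansion. With this aim in view, Kopper and M\"uller [KM] renormalized spontaneously broken $SU(2)$ gauge theory by flow equations, which start from a regularized functional integral. Their method was extended to massless Yang-Mills theory in [FHH], [EGK]. All these results concern formal power series. The question behind them is whether the functional integral of a four-dimensional nonabelian gauge theory has a limit when the cutoff is removed. This is the ultraviolet part of the problem formulated in [JW].

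The closest earlier work is that of Ba{\l}aban. He controlled the block spin transformations of four-dimensional lattice gauge theory for small fields [B3], and then proved ultraviolet stability bounds on a torus [B4]. These bounds do not give the convergence of expectation values; see [JW] and the recent account [DTS]. Magnen, Rivasseau and S\'en\'eor [MRS] treated a gauge fixed $SU(2)$ theory with an infrared cutoff. For the state of the art in two dimensions see [BCHZ]. The preprint [FaS] announces a four-dimensional construction with a mass gap, starting from strong coupling expansions. We have not verified it and do not use it.

Here we prove convergence for pure $SU(N)$ theory with Wilson's action [W], for each fixed $N\ge N_0$. The constant $N_0$ is absolute, but we do not compute it. The torus may be arbitrarily large, and one estimate is uniform in its size, so that we also obtain measures on $\RR^4$. In all these measures the plaquette variables of size $r\to0$ fluctuate like $|\log r|^{-1/2}$, with the coefficient predicted in [GW], [P]. Small $N$, Higgs fields, rotation invariance, local field operators, uniqueness of the infinite volume limit and the mass gap are not treated.

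The reason for taking $N$ large is the following. A lattice of spacing $r$ has of order $r^{-4}$ plaquettes. A block field which is large at one of them has a classical action of at least some $c>0$, and so a weight $e^{-c/g(r)^2}$. If fields are measured in the Hilbert-Schmidt norm, $c$ does not depend on $N$, whereas $1/g(r)^2$ grows like $N|\log r|$. For large $N$ the action therefore beats the entropy, and on small scales large fields should not occur at all. The same balance is known from the study of dislocations [L], [GKLSW].

Two things are needed to turn this into a proof. The first is a small field renormalization group whose domain does not shrink with $N$ or with the coupling. We use Ba{\l}aban's averages and his formulas for the linear theory [B1], [B2], and analytic effective actions as in [GK], [B3]. We work one step at a time, in an algebra of covariant power series in the curvature. The Morse lemma in this algebra turns the fluctuation measure into a product measure. The second is a bound on the probability of a large field which uses only small field information. By reflection positivity we compare any torus with a torus of six blocks per side, on which a crude global estimate is enough. The reflections lose control of the field near the walls. We recover it from the fact that the block fields nearly solve the classical field equation. The comparison uses chessboard estimates [FILS] and a trace inequality in the spirit of [SS].

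Section 2 defines the model and states the theorem. Section 3 constructs the effective actions for small fields. Section 4 shows that large fields are absent, and Section 5 removes the cutoffs. Appendix A contains the linear theory, Appendix B a normal form for covariant series, and Appendix C the one-loop coefficient. A reader who accepts Propositions 1 to 3 can skip their proofs and go on to Section 4.

\section{The lattice action and the block fields}

Let $G=SU(N)$, let $\g$ be its Lie algebra, and $D=N^2-1$. We use the norm $|X|=(\tr X^*X)^{1/2}$. It is submultiplicative, so the exponential, logarithmic and Campbell-Hausdorff series have majorants independent of $N$. Fix a continuous function $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi(1)=0$. Put $\Log e^X=\chi(|X|)X$ for $X\in\g$, $|X|\le1$, and $\Log=0$ on the rest of $G$.

A lattice gauge field assigns $U_b\in G$ to each oriented bond $b$, and $U_b^{-1}$ to the reversed bond. We write $U(\Gamma)$ for the ordered product along a path $\Gamma$, and $U_p$ for the product around a plaquette $p$, starting at its lowest corner $x_p$. For $t\le\frac12$ let
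\[
\cD(t)=\{U:\ U_p=e^{F_p}\text{ with }F_p\in\g,\ |F_p|\le t,\text{ for all }p\}.
\]
Wilson's measure on a finite torus is
\begin{equation}\label{wil}
\cZ^{-1}e^{-\beta s_0(U)}dU,\qquad s_0(U)=\tfrac12\sum_p|U_p-1|^2,
\end{equation}
where $dU$ is the product Haar measure and $\beta=2/g^2$.

Let $L$ be odd. The block $\Box_y$ is the cube of $L^4$ sites centred at $Ly$, and $\pi(x)=y$ for $x\in\Box_y$. A \emph{staircase} is a shortest path which uses the four directions one after the other, in one of the 24 orders. For a coarse bond $c=(y,y+e)$ let $\Gamma_c$ be the segment $[Ly,Ly+Le]$. Consider the paths $\Gamma$ which follow a staircase from $Ly$ to some $x\in\Box_y$, then the segment $[x,x+Le]$, and then the translated staircase backwards to $Ly+Le$. The block field $V=\Bl U$ is
\begin{equation}\label{block}
V_c=\exp\Big(\underset{\Gamma}{\rm average}\ \Log\big(U(\Gamma)U(\Gamma_c)^{-1}\big)\Big)\,U(\Gamma_c).
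\end{equation}
The map $\Bl$ is continuous and gauge covariant. It commutes with coarse translations and with the hypercubic group, reflections included. $V_c$ depends only on the bonds inside $\Box_y\cup\Box_{y+e}$.

Let $\ell\in\{6,12,18,\dots\}$ or $\ell=\infty$. The lattice of \emph{level} $k\ge0$ is $L^{-k}\ZZ^4/\ell\ZZ^4$, or $L^{-k}\ZZ^4$ if $\ell=\infty$. As in [F], a continuum gauge field is described by its averages on all scales. Thus let $\mathcal A_\ell$ be the compact space of sequences $(U^{(k)})_{k\ge0}$ of gauge fields on these lattices with $U^{(k-1)}=\Bl U^{(k)}$. Gauge transformations and the hypercubic group act on $\mathcal A_\ell$. So do translations by $L^{-j}\ZZ^4$ for each $j$: they act on the levels $k\ge j$, and these determine the others. For finite $\ell$ let $\PP_{K,\ell}$ be the measure (\ref{wil}) for $U^{(K)}$, with a bare coupling $\beta=\beta^{(K)}$. We put
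\begin{equation}\label{bstar}
b_*=\frac{11N}{12\pi^2}\log L .
\end{equation}

\noindent\textbf{Theorem}\\
\emph{There are absolute constants $L$ and $N_0$ such that for each $N\ge N_0$ there are bare couplings $\beta^{(K)}$, independent of $\ell$, with $\beta^{(K)}/K\to b_*$ and the following properties.}

\emph{(i) For each finite $\ell$ and each $k$, the law of $U^{(k)}$ under $\PP_{K,\ell}$ converges in total variation as $K\to\infty$. The limits define a probability measure $\PP_\ell$ on $\mathcal A_\ell$.}

\emph{(ii) Let $\PP_\infty$ be any weak limit point of the $\PP_\ell$ on $\mathcal A_\infty$ as $\ell\to\infty$. For $\ell\le\infty$ the measure $\PP_\ell$ is invariant under the transformations listed above. It is reflection positive for $x_1\to-x_1$, on the continuous functions of the bonds in $0<x_1<\ell/2$. There is a constant $\Theta$, independent of $\ell$, such that}
\begin{equation}\label{lac}
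\PP_\ell(\cE)\le\Theta\,\PP_6(\cE)^{1/16}
\end{equation}
\emph{for every event $\cE$ which depends only on bonds, of any levels, inside $(0,3)^4$.}

\emph{(iii) For $\ell\le\infty$ and any plaquettes $p_k$ of level $k$, the matrices $\sqrt{b_*k}\,(U^{(k)}_{p_k}-1)$ converge in law under $\PP_\ell$, as $k\to\infty$, to the centred Gaussian on $\g$ with covariance $\sigma^2\cdot1$, where}
\[
\sigma^2=\int_{\RR^4}\frac{d^4\theta}{(2\pi)^4}\,\frac{\theta_1^2+\theta_2^2}{|\theta|^2}\,
w(\theta_1)^4w(\theta_2)^4w(\theta_3)^2w(\theta_4)^2,\qquad w(t)=\frac{\sin(t/2)}{t/2}.
\]

Statement (iii) is asymptotic freedom. It shows that the limit is not concentrated on flat fields, is not Haar distributed, and is not scale invariant.

The constants are chosen in this order: $L$ large, $\ka$ and $\la$ small, $\eps$ small, then $\eps_1$, $\eps_2$, and then $N_0$. The letters $C,c$ denote positive constants. In Section 3 they are absolute, and $C_L$ depends only on $L,\ka,\la$. From Section 4 on, $C$ and $c$ may depend on all the constants chosen before $N_0$. Only constants written $C_N$ depend on $N$. No constant depends on the cutoff or the volume.

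\section{Renormalization without large fields}

In this section all lattices are rescaled to unit spacing. The index $\nu$ counts the steps already performed, and $\nu=*$ denotes the limit $\nu\to\infty$. Lattice distances are $\ell^1$ distances. Tori have side $n\ge6$.

\subsection{The linear theory}

Up to a gauge transformation of the coarse field, the linearization of $\Bl$ is
\[
(QA)(y,y+e)=L^{-4}\sum_{x\in\Box_y}A([x,x+Le]).
\]
Let $d$ be the lattice exterior derivative. Put $q_0(A)=\frac12\|dA\|^2$ and $q_{\nu+1}(A')=\min\{q_\nu(A):QA=A'\}$. The following lemma is proved in Appendix A.

\begin{lemma}\label{lin}
(a) $q_\nu(A)=\frac12\langle dA,\Omega_\nu dA\rangle$, where the symbol of $\Omega_\nu$ is analytic and bounded by $C$ in a strip of width $c$, and $\Omega_\nu\ge c$.\\
(b) The minimizer satisfies $dA=H_\nu dA'$ and $(dA)_{p+e_\mu}-(dA)_p=(H^\mu_\nu dA')_p$, where
\[
|H_\nu(p,P)|+L^{1/2}|H_\nu^\mu(p,P)|\le CL^{-2}e^{-c|x_P-x_p/L|}.
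\]
$H_\nu$ maps a constant 2-form $f$ to $L^{-2}f$, and $H_\nu^\mu$ maps it to $0$.\\
(c) All these kernels converge as $\nu\to\infty$.
\end{lemma}

A translation invariant kernel on plaquettes is a function $e(z)$, $z\in\ZZ^4$, with values in the real $6\times6$ matrices. Put $\|e\|=\sum_z|e(z)|(1+|z|)\exp(\ka|z|)$. We call $e$ \emph{neutral} if it defines a symmetric operator and $\sum_ze(z)=0$.

For $|z|>L$ put $H^{[z]}(p,\cdot)=H_\nu(p+z,\cdot)-H_\nu(p,\cdot)$. For $|z|\le L$ let $H^{[z]}(p,\cdot)$ be the sum of the kernels $\pm H_\nu^\mu$ along a staircase from $p$ to $p+z$. The two expressions agree on exact forms. For neutral $e$ define
\begin{equation}\label{Te}
\cT_\nu e=\text{symmetric part of }\sum_{x,z}H_\nu(x,\cdot)^Te(z)H^{[z]}(x,\cdot),
\end{equation}
where $x$ stands for the six plaquettes at $x$. Then $\cT_\nu e$ is neutral, and it gives the same quadratic form on exact forms as $H_\nu^TeH_\nu$. The sum over $x$ contributes $CL^4$ and the first kernel $CL^{-2}$. The last kernel, with its weight, contributes at most $CL^{-5/2}(1+|z|)e^{\ka|z|}$. Hence
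\begin{equation}\label{Tc}
\|\cT_\nu e\|\le CL^{-1/2}\|e\|.
\end{equation}
Define $g_0=1$ and $g_{\nu+1}=H_\nu^TH_\nu+\cT_\nu(g_\nu-1)$. By Lemma \ref{lin}(b), $H_\nu^TH_\nu-1$ is neutral and has norm at most $C$. Therefore
\begin{equation}\label{gnu}
g_\nu-1\text{ is neutral},\quad\|g_\nu\|\le C,\quad\|g_\nu-g_*\|\to0,\quad
\tfrac12\langle dA,g_\nu dA\rangle=q_\nu(A).
\end{equation}

\subsection{Covariant series}

Besides the curvatures $F_p$ we use finitely many $\g$-valued fluctuation variables $\zeta_i$ per site of $\ZZ^4$. Each $F_p$ and $\zeta_i$ transforms in the adjoint representation at its site. A \emph{monomial} of degree $j\ge0$ with root $x$ is an expression $T(U)[X_1,\dots,X_j]$ with the following properties. Each argument is one of the $F_p$ or $\zeta_i$. $T(U)$ is a $j$-linear map with scalar values or values in $\g$. It is a polynomial in the entries of the matrices $\Ad U_b$, of degree at most $m_b$ in the bond $b$. The bonds with $m_b>0$ form, together with $x$, a finite connected graph which contains the sites of all arguments. The expression is gauge invariant, or transforms in the adjoint representation at $x$.

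The numbers $m_b$ are part of the data and may be increased. We call $|m|=\sum m_b$ the length. If $j'$ of the arguments are fluctuation variables, the \emph{weight} of the monomial is
\[
\sup_U\|T(U)\|\ \eps^j\la^{j'}e^{\ka|m|},
\]
with the multilinear operator norm and the supremum over all $G$-valued $U$. A \emph{series} is a formal sum of monomials with a common root. Its norm $\|\cdot\|_{\eps,\ka}$ is the sum of the weights, and the series of finite norm form a Banach space. Such a series defines a function for $U\in\cD(\eps)$, $|\zeta_i|\le\la\eps$. On a torus it is evaluated on the periodic extension of the fields. We use three rules.

(R1) Replacing the arguments by series, whose norms are at most $\vartheta\le1$ times the weights of these arguments, multiplies the weight of a monomial of degree $j$ by at most $\vartheta^j$. So the usual majorant arguments apply: Cauchy estimates after halving $\eps$, Lipschitz bounds, and the contraction principle. Matrices of series, that is, series with one more linear argument of weight one, form a Banach algebra under the row sum norm.

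(R2) If the $Z_b$ are $\g$-valued series of norm at most $z$, rooted at the initial point of $b$, then replacing $T(U)$ by $T(e^ZU)-T(U)$ gives a series of norm at most $e^{2z|m|}-1$ times the weight. Indeed, for $X\in\g$ the function $t\mapsto T(e^{tX}U_b)$ is a bounded exponential sum with frequencies at most $2m_b|X|$. By Bernstein's inequality the Lie derivative multiplies the supremum by at most $2m_b|X|$. It preserves the degrees $m_b$, so we can iterate and sum the Taylor series.

(R3) A \emph{functional} is the sum of all translates of a scalar series, and has the norm of this series. In a functional we may move the root of each monomial within its graph.

Let $\tau_{xy}$ be the average of $\Ad U(\Gamma)$ over the staircases $\Gamma$ from $x$ to $y$. For a numerical kernel $e$ we write $[e]$ for the operator obtained by inserting $\tau$ between the two sites. It is symmetric if $e$ is. The Taylor expansion of a series always means its expansion in $(A,\zeta)$, where $U=e^A$. The next lemma is proved in Appendix B.

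\begin{lemma}\label{nf}
There is an absolute $C_0$ such that the following holds for $C_0\eps\le\ka\le1/C_0$.\\
(a) A monomial of degree $j\le2$ equals $T(1)[\tilde X_1,\dots,\tilde X_j]$ plus a series whose monomials have at least one more curvature argument. Here $\tilde X$ is $X$ transported to the root along the staircase of a fixed order.\\
(b) Let $j\le3$. A series whose Taylor expansion has no terms of order less than $j$ equals a series of degree $\ge j$.\\
(c) A functional without fluctuation variables equals ${\rm const}\cdot n^4+\frac12\langle F,[e]F\rangle+r$, with $e$ symmetric and $r$ of degree $\ge3$.\\
These are equalities of functions. The new series are given by linear maps, independent of $\eps$, from $\|\cdot\|_{\eps,C_0\ka}$ to $\|\cdot\|_{\eps,\ka}$, with bounds that depend only on $\ka$. In (c) the kernel is measured by $\eps^2\|e\|$.
\end{lemma}

Let $\cB$ be the Banach space of pairs $E=(e,r)$, where $e$ is neutral and $r$ is a functional of degree $\ge3$ without fluctuation variables. Its norm is $\|E\|=\eps^2\|e\|+\|r\|_{\eps,\ka}$. We identify $E$ with the functional $\frac12\langle F,[e]F\rangle+r$. These are the irrelevant terms.

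We write $\|\cdot\|=\|\cdot\|_{\eps,\ka}$ and $\|\cdot\|_+=\|\cdot\|_{\alpha\eps,\alpha\ka}$, where $\alpha$ is a large absolute constant. During one renormalization step, $\alpha$ is divided by an absolute factor a bounded number of times, in Cauchy estimates, lattice rotations and applications of Lemma \ref{nf}. Its initial value is chosen before $L$, and so large that $\alpha\ge2$ at the end.

\subsection{The classical step}

For a coarse field $V$ let $\pi^*V$ be the fine field which is $1$ inside the blocks, and $V_c$ on all bonds joining the two blocks of $c$.

\begin{lemma}\label{pull}
Let $U_b=e^{Z_b}(\pi^*V)_b$. Suppose that $Z_b$ and $F_p(U)$ are series of degree $\ge1$ on the coarse lattice, covariant under its translations, with $\|Z_b\|_+\le C_L\eps$ and $\|F_p(U)\|_+\le\vartheta\eps$, $\vartheta\le\frac12$. If $f$ is a functional of $U$ of degree $\ge j$, then $f(U)$ is a coarse functional of degree $\ge j$, and
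$\|f(U)\|_+\le2L^4(2\vartheta)^j\|f\|$.
\end{lemma}
\proof Take one monomial, with root in $\Box_0$. For $a\in\Box_0$ let $\pi_a(x)=\pi(x+a)$. A given bond is mapped to a bond, rather than a point, for a fraction $1/L$ of all $a$. So we can choose $a$ such that these bonds carry total degree at most $|m|/L$.

Let $u(x)$ be the transport by $V$ along a staircase from $\pi_ax$ to $\pi x$. It has at most four bonds. The gauge transform of $U$ by $u$ is $e^{Z'}\pi_a^*V$, where $e^{Z'_b}$ is the product of $e^{\Ad u\,Z_b}$ and the holonomy of a coarse loop of length at most 10. Thus $Z'_b$ has degree $\ge1$ and norm at most $C_L\eps$. By gauge invariance we may evaluate the monomial on this field, with the arguments $\Ad u\,F_p(U)$. These have norm at most $2\vartheta\eps$. By (R1) and (R2), the factor $e^{\ka|m|}$ is replaced by $\exp(\alpha\ka|m|/L+C_L\eps|m|)$, which is smaller. Joining the new root to $0$ costs at most a factor 2, and there are $L^4$ roots. \qed

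Fix a spanning tree in $\Box_0$ and translate it to all blocks. A field is in \emph{tree gauge} if $U_b=1$ on these trees. This gauge is reached by a unique gauge transformation which is trivial at the block centres. Such a transformation does not change $\Bl U$. So gauge invariant integrals at fixed $\Bl U$ may be taken in tree gauge.

\begin{prop}\label{cl}
There are functionals $s_\nu=\frac12\langle F,[g_\nu]F\rangle+r_\nu$, starting with Wilson's $s_0$, where $r_\nu$ has degree $\ge3$ and $\|r_\nu\|\le C_L\eps^3$. There are coordinates $U=U_\nu(V,\xi)$ for fields in tree gauge, defined for $V\in\cD(\eps)$, $|\xi_i|\le\la\eps$, with $\Bl U=V$. On every torus they have the following properties.\\
(a) $s_\nu(U_\nu(V,\xi))=s_{\nu+1}(V)+\frac12\sum_i|\xi_i|^2$.\\
(b) There is $R=R(L)\ge50$ such that for $t\le\eps$ the image of $\{V\in\cD(t),|\xi_i|\le\la t\}$ lies in $\cD(t/2)$ and contains all fields of $\cD(t/R)$ in tree gauge.\\
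(c) For $E\in\cB$ we have $\|E(U_\nu(V,\xi))\|_+\le C_L\|E\|$ and $E(U_\nu(V,0))=(\cL_\nu E)(V)$, where $\cL_\nu$ is a linear operator on $\cB$ of norm at most $\frac14$.\\
(d) If the coarse torus has side $n$, then
$dU={\rm const}^{\,n^4}\exp\big(-J_\nu(V,\xi)+O(C_Nn^4e^{-\ka n})\big)\,dV\,d\xi$, with a functional $J_\nu$ such that $\|J_\nu\|_+\le C_N$.\\
(e) All these series and operators converge in norm as $\nu\to\infty$.
\end{prop}

\proof \emph{Step 1: coordinates on the fibres of $\Bl$.} Let $W_c$ be the variable on the middle bond of $\Gamma_c$. Write $U=e^B\pi^*W$, where $B$ vanishes on tree bonds and middle bonds. Its other components $B_i$ are fluctuation variables, each attached to the block in which its positively oriented bond begins. Every $e^{B_i}$ is the holonomy of a loop inside one block or two adjacent blocks.

Each path in (\ref{block}) passes only once from $\Box_y$ to $\Box_{y+e}$. For small $B$ we therefore have $V_c=e^{Y_c}W_c$, where $Y_c$ is a Lie series without constant term in the variables $B_i$ at $y$ and $\Ad W_c\,B_i$ at $y+e$. We insert $\Ad W_c=e^{-\ad Y_c}\Ad V_c$ and solve for $Y_c$ by contraction. So $W_c\mapsto V_c$ is a diffeomorphism of $G$ at fixed $B$, and $U=e^Z\pi^*V$. Here $Z$ and $F_p(U)$ are finite range series in $(V,B)$ of degree $\ge1$.

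\emph{Step 2: the linear minimizer.} In the linearized theory $B$ is a finite range linear function of $dA$. Hence
\begin{equation}\label{quad}
q_\nu(A)=q_{\nu+1}(A')+\tfrac12\big\langle B-\Xi\,dA',\Delta\,(B-\Xi\,dA')\big\rangle ,
\end{equation}
where $\Xi$ is $H_\nu$ followed by a finite range operator. By Lemma \ref{lin}(a), $C_L^{-1}\le\Delta\le C_L$, and the symbol of $\Delta$ is analytic. Therefore $P_t=1-t+t\Delta^{-1/2}$ and $P_t^{-1}$, $0\le t\le1$, decay exponentially, at a rate that depends only on $L$. We take $\alpha\ka$ much smaller than this rate and than the rate in Lemma \ref{lin}. Substitute
\[
B=[\Xi]F+[P_1]\zeta ,
\]
where $F$ and the transports are now those of $V$.

We shall repeatedly use the following remark. If a series of degree $\ge j$ has norm at most $C_L$ for one value of $\eps$ depending only on $L$, then its norm is at most $C_L\eps^j$ for smaller $\eps$. Thus, by Lemma \ref{nf}(a), $[P_t][P_t^{-1}]-1$ and $[P_t^{-1}][P_t]-1$ have norm at most $C_L\eps$. So $[P_t]$ has an inverse of norm at most $C_L$. By Lemma \ref{nf}(b), $F_p(U)$ is the sum of $([H_\nu]F)_p$, a term linear in $\zeta$ of norm $\le C_L\la\eps$, and a series of degree $\ge2$ of norm $\le C_L\eps^2$. Choosing first $\la$ and then $\eps$, we obtain
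\begin{equation}\label{Fsmall}
\|F_p(U)\|_+\le CL^{-2}\eps .
\end{equation}
Lemma \ref{pull} now gives, for every $r$ of degree $\ge3$,
\begin{equation}\label{rc}
\|r(U)\|_+\le CL^{-2}\|r\|\le\tfrac1{16}\|r\| .
\end{equation}

\emph{Step 3: the quadratic terms.} We claim that
\begin{equation}\label{w}
s_\nu(U)=\tfrac12\langle F,[g_{\nu+1}]F\rangle+\tfrac12\sum_i|\zeta_i|^2+w(V,\zeta),\qquad
\|w\|_+\le\tfrac1{16}\|r_\nu\|+C_L\eps^3,
\end{equation}
with $w$ of degree $\ge3$. The term $r_\nu(U)$ is covered by (\ref{rc}). By Lemma \ref{pull}, the quadratic term of $s_\nu$ becomes a series of degree $\ge2$. We sort its monomials of degree two.

Those of type $FF$ have the same second order Taylor term as the part $x\in\Box_0$ of the sums defining $g_{\nu+1}$, see (\ref{Te}). We use this part, with transports inserted, as the series for $\frac12\langle F,[g_{\nu+1}]F\rangle$. Its norm $\|\cdot\|_+$ is finite, because $z$ enters the lengths only through $|z|/L$. The monomials of type $F\zeta$ are rooted at their $\zeta$. Those of type $\zeta\zeta$ are split into two halves, rooted at one $\zeta$ each. By (\ref{quad}), the second order Taylor terms of these two series are $0$ and $\frac12\sum|\zeta_i|^2$, summed over the variables at the root. Lemma \ref{nf}(b) with $j=3$ gives (\ref{w}).

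The argument for the type $FF$ also applies to any neutral $e$. At $\zeta=0$ it turns $\frac12\langle F,[e]F\rangle$ into $\frac12\langle F,[\cT_\nu e]F\rangle$ plus a series of degree $\ge3$ and norm $\le C_L\eps^3\|e\|$. By (\ref{Tc}) and (\ref{rc}), the map $E\mapsto E(U)|_{\zeta=0}$ has norm at most $\frac18$ on $\cB$.

\emph{Step 4: the Morse lemma.} Assume $\|w\|_+\le C_L\eps^3$. The equation $\zeta=-\nabla_\zeta w(V,\zeta)$ is solved by contraction. Its solution $\zeta_0(V)$ has degree $\ge2$ and norm $\le C_L\eps^2$. Put
\[
r_{\nu+1}=w(V,\zeta_0)+\tfrac12\sum_i|\zeta_{0,i}|^2 .
\]
The difference $r_{\nu+1}-w(V,0)$ has degree $\ge3$. It vanishes for $w=0$ and has Lipschitz constant $C_L\eps$ in $w$. So $r_\nu\mapsto r_{\nu+1}$ is a contraction of a ball of radius $C_L\eps^3$ into itself. This ball contains $r_0$, since $\|r_0\|\le C\eps^4$.

Let $\eta=\zeta-\zeta_0$ and $\Sigma=2\int_0^1(1-t)\nabla^2_\zeta w(V,\zeta_0+t\eta)\,dt$. This is a symmetric matrix of series, of degree $\ge1$ and norm $\le C_L\eps$. Taylor's formula gives $s_\nu(U)=s_{\nu+1}(V)+\frac12\langle\eta,(1+\Sigma)\eta\rangle$. Put $\xi=(1+\Sigma)^{1/2}\eta$. Inverting by contraction we get
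\[
\zeta=\xi+v(V,\xi),\qquad v\text{ of degree}\ge2,\qquad\|v\|_+\le C_L\eps^2 .
\]
These operations commute with restriction to periodic fields, so (a) holds exactly on every torus.

The first inclusion in (b) follows from (\ref{Fsmall}), since the series has degree $\ge1$. If $U\in\cD(t/R)$, then $B$, the curvature of $V$, $\zeta$ and $\xi$ are in turn bounded by $C_Lt/R$. This gives the second inclusion. The first bound in (c) is Lemma \ref{pull}. Passing from $\zeta=0$ to $\zeta=\zeta_0$ changes $E(U)$ by a series of degree $\ge3$ and norm $\le C_L\eps\|E\|$. With Step 3 this proves (c).

\emph{Step 5: the Jacobian.} It is the product of the Haar densities of $B_i\mapsto e^{B_i}$, the Jacobians of $V_c\mapsto W_c$, $\det[P_1]$, and $\det(1+\nabla_\xi v)$. We have
\[
\log\det[P_1]=\int_0^1{\rm Tr}\,([P_1]-1)[P_t]^{-1}dt .
\]
The other factors are determinants of matrices close to $1$. So the logarithm of the Jacobian is the trace of matrices of series of norm $\le C_L$. Their diagonal entries on $\ZZ^4$ define $-J_\nu$, and the trace over $\g$ costs a factor $D$. On a torus the trace also contains entries which join a variable to one of its periodic copies. These have length at least $n$, which gives the error in (d).

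Finally, every operation above is continuous in the kernels of Lemma \ref{lin}, in $g_\nu$ and in $r_\nu$. The kernels and $g_\nu$ converge, and the recursion for $r_\nu$ is a uniform contraction. This proves (e). \qed

\subsection{The fluctuation integral}

Put $\eps_1=\eps/R$ and $\delta=\la\eps_1$. Let $\langle\cdot\rangle_\beta$ denote the expectation for independent $\xi_i$ with density proportional to $e^{-\beta|\xi_i|^2/2}$ on $|\xi_i|\le\delta$.

\begin{lemma}\label{clu}
Let $W(V,\xi)$ be a functional with $\|W\|_+\le M$, all of whose monomials contain a fluctuation variable. For $\beta$ large, depending on $M$ and $N$, there is a functional $W^\sharp(V)$ such that
$|\log\langle e^{-W}\rangle_\beta+W^\sharp|\le n^4e^{-\ka n}$ on $\cD(\eps)$, on every torus. It extends holomorphically to complex $W$ and to complex $\beta'$ with $|\beta'-\beta|\le1$. On this set $\|W^\sharp\|_+\to0$ uniformly as $\beta\to\infty$.
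\end{lemma}
\proof Root each monomial at its first fluctuation variable, so that $W=\sum_iW_i$. Expand $e^{-W_i}=1+\sum_ff$. Each term $f$ is $\pm1/j!$ times a product of $j\ge1$ monomials of $W_i$, and so contains $\xi_i$ at least $j$ times. We call $i$ its anchor. Let $m(f)$ be its number of fluctuation arguments, and put
\[
a(f)=\|f\|_+\,25^{-m(f)}\big\langle(|\xi_i|/\delta)^j\big\rangle_\beta .
\]
We have $\delta\le\la\eps/50$. Also, the one-variable density for $\beta'$ is at most twice that for $\beta$ in absolute value. Hence the expectation of a connected product of terms with distinct anchors is a monomial in $V$ of weight at most $\prod a(f)$. Since $e^3<25$, translation invariance gives
\[
\eta:=\sup_i\sum_{f\text{ containing }\xi_i}a(f)e^{2m(f)}\le C_L\big\langle e^{M|\xi_i|/\delta}-1\big\rangle_\beta ,
\]
and this tends to zero as $\beta\to\infty$.

A polymer $\gamma$ is a finite set of terms with distinct anchors, connected through common fluctuation variables. Its activity is the expectation of their product. Put $a(\gamma)=\prod a(f)$, and let $|\gamma|$ be the number of its variables. By independence, $\langle e^{-W}\rangle$ is the partition function of polymers with disjoint sets of variables. Summing over spanning trees from the leaves gives $\sum_{\gamma\ni\xi_i}a(\gamma)e^{|\gamma|}\le\eta$ if $\eta\le1$. This is the Koteck\'y-Preiss condition [KP]. Under it the logarithm of the partition function is the absolutely convergent sum over clusters, and the clusters containing $\gamma$ have total weight at most $a(\gamma)e^{|\gamma|}$.

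Each cluster is a monomial in $V$. The sum over clusters on $\ZZ^4$ defines $-W^\sharp$, with $\|W^\sharp\|_+\le C_L\eta$. The same estimates hold on the torus, and the clusters of length less than $n/2$ are the same in both cases. The value of any other cluster is at most $e^{-\alpha\ka n/2}$ times its weight. \qed

We call a functional \emph{symmetric} if its restriction to $\cD(\eps_1)$ is invariant under the hypercubic group, on every torus. The image of a measure under $\Bl$ is written $\Bl_*$.

\begin{prop}\label{step}
There are $M$ and $\beta_{\min}$, depending on $N$, and maps
\[
\beta'=\beta-b_\nu+\cR_\nu(\beta,E),\qquad E'=\cL_\nu E+E^1_\nu+\cR'_\nu(\beta,E),
\]
defined for $\beta\ge\beta_{\min}$ and $E\in\cB$, $\|E\|\le M$, with $E'\in\cB$, $\|E'\|\le M$. The remainders $\cR_\nu,\cR'_\nu$ and their first derivatives tend to zero as $\beta\to\infty$, uniformly in $\nu$ and $E$. The maps converge as $\nu\to\infty$, uniformly on bounded sets, and $b_\nu\to b_*$.

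If $E$ is symmetric, so is $E'$. In that case put $S=\beta s_\nu+E$ and $S'=\beta's_{\nu+1}+E'$. There is a number $c'$, independent of $n$, such that with $\omega=C_Nn^4e^{-\ka n}$
\begin{equation}\label{sand1}
e^{-\omega}\,\Bl_*\big(1_{\cD(\eps_1/R)}e^{-S}dU\big)\le1_{\cD(\eps_1)}e^{-S'-c'n^4}dV\le e^{\omega}\,\Bl_*\big(1_{\cD(\eps_1)}e^{-S}dU\big).
\end{equation}
\end{prop}
\proof For $V\in\cD(\eps_1)$ we integrate $e^{-S}$ over $|\xi_i|\le\delta$. Let $W$ consist of the monomials of $E(U_\nu)+J_\nu$ which contain $\xi$. By Proposition \ref{cl} and Lemma \ref{clu}, (\ref{sand1}) holds, for a suitable constant, with
\[
\beta s_{\nu+1}+\cL_\nu E+I,\qquad I=J_\nu(\cdot,0)+W^\sharp,
\]
in place of $S'$.

By Proposition \ref{cl}(a),(b), $U_\nu(V,0)$ is, up to gauge, the only critical point of $s_\nu$ on $\Bl^{-1}(V)\cap\cD(\eps_1)$. By induction all $s_\nu$ are symmetric, and $\cL_\nu E$ is symmetric if $E$ is. The two outer measures in (\ref{sand1}) are invariant under the hypercubic group. So the inequalities remain true if $I$ is replaced by any of its images, and therefore also by their average $\bar I$. A lattice rotation moves the base corner of a plaquette by at most two bonds, which only reduces $\alpha$.

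By Lemma \ref{nf}(c), $\bar I={\rm const}\cdot n^4+\frac12\langle F,[e]F\rangle+r$. The matrix $\sum_ze(z)$ is determined by the values of $\bar I$ on abelian fields of constant curvature $O(n^{-2})$, as $n\to\infty$. It therefore commutes with the hypercubic group, which acts irreducibly on constant 2-forms. So it equals $-b\cdot1$ for a number $b$, and
\[
\bar I={\rm const}\cdot n^4-b\,s_{\nu+1}+E'',\qquad E''\in\cB .
\]
Put $\beta'=\beta-b$ and $E'=\cL_\nu E+E''$.

The pair $(b,E'')$ is a bounded linear function of $I$. The term $J_\nu(\cdot,0)$ contributes $(b_\nu,E_\nu^1)$, which is bounded by some $C_N$ and does not depend on $\beta$ or $E$. Take $M=2C_N+2$. The term $W^\sharp$ gives the remainders. We apply Lemma \ref{clu} for complex $E$ with $\|E\|\le2M$, and bound the derivatives by Cauchy's estimate. Convergence follows from Proposition \ref{cl}(e). The limit of $b_\nu$ is computed in Appendix C. \qed

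\subsection{The flow of the coupling}

Start at level $K$ with $(\beta_K,E_K)=(\beta^{(K)},0)$ and apply Proposition \ref{step} repeatedly. This gives effective actions $S_k=\beta_ks_{K-k}+E_k$ for $0\le k\le K$. Our renormalization condition is to prescribe $\beta_0$.

\begin{prop}\label{flow}
For every large $\beta_0$, depending on $N$, the bare couplings $\beta^{(K)}$ can be chosen so that the flow ends at $\beta_0$ for all $K$. Then $\beta^{(K)}/K\to b_*$, and
\begin{equation}\label{af}
\beta_j-\beta_k\ge0.9\,b_*(j-k)-C_N\qquad(k\le j\le K).
\end{equation}
For each $k$, the pair $(\beta_k,E_k)$ converges as $K\to\infty$. The limits satisfy $\beta_k/k\to b_*$.
\end{prop}
\proof Increase $\beta_{\min}$ so that $|\cR_\nu|\le b_*/20$, and so that both remainders have Lipschitz constants at most $\eta=1/100$. For $\beta<\beta_{\min}$ give the remainders their values at $\beta_{\min}$. Then (\ref{af}) holds, since $b_\nu\to b_*$. For fixed $K$, $\beta_0-\beta_K$ is a bounded continuous function of $\beta_K$, so $\beta_0$ takes every value. If $\beta_0\ge\beta_{\min}+C_N$, all $\beta_k$ are at least $\beta_{\min}$. The two asymptotic statements follow because $b_\nu\to b_*$ and $\cR_\nu\to0$ as $\beta\to\infty$.

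Compare the flows for two cutoffs. Let $x_k$ and $y_k$ be the upper limits, as both cutoffs tend to infinity, of the distances between the two values of $\beta_k$ and of $E_k$. Then $x_0=0$, $x_k\le C_Nk$, $y_k\le2M$, and
\[
x_k\le x_{k-1}+\eta(x_k+y_k),\qquad y_{k-1}\le\tfrac13y_k+\eta x_k .
\]
For $X=\sup2^{-k}x_k$ and $Y=\sup2^{-k}y_k$ this gives $X\le\frac12X+\eta(X+Y)$ and $Y\le\frac23Y+2\eta X$. Hence $X=Y=0$. \qed

\section{Absence of large fields}

We fix $K$ and $\beta^{(K)}$. When a level $k<K$ is under consideration, $\PP^n$ and $\cZ^n$ denote Wilson's measure and partition function on the torus with $n\in6\NN$ sites of level $k$ per side. Let $\eps_2\le\eps_1/(4R)$; it will be fixed in Section 4.2. A plaquette of any level is \emph{good} if its holonomy is $e^F$ with $F\in\g$, $|F|\le\eps_2$. Otherwise it is \emph{bad}.

Let $\cG_k$ be the event that $U^{(j)}\in\cD(2\eps_2)$ for all $k<j\le K$. By Proposition \ref{cl}(b),
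\begin{equation}\label{tdef}
U^{(k)}\in\cD(t_1)\ \text{ on }\cG_k,\qquad t_1=2R\eps_2 .
\end{equation}
Iterating (\ref{sand1}) we find a number $c_k$, independent of $n$, such that the measure $\mu_k=(\cZ^n)^{-1}1_{\cD(\eps_1)}e^{-S_k-c_kn^4}dV$ satisfies
\begin{equation}\label{sand}
e^{-\omega}\,\PP^n(\cG_k,\,U^{(k)}\in\cdot\,)\le\mu_k\le e^{\omega}\,\PP^n(U^{(k)}\in\cdot\,),\qquad\omega\le C_Ne^{-\ka n/2}.
\end{equation}
Since $70\cdot0.9\cdot11/(12\pi^2)>5$, the bound (\ref{af}) gives
\begin{equation}\label{ent}
\sum_{j\ge k}L^{4(j-k)}e^{-a\beta_j}\le C_Ne^{-a\beta_k},\qquad e^{-a\beta_k}\le C_NL^{-5k},\qquad\text{if }\ 70/N\le a\le1 .
\end{equation}

We shall use the chessboard estimate [FILS], [Bi, Theorem 5.8]. Cut the torus into $\mathcal N$ equal closed cubes with corners at lattice sites, an even number in each direction. We call them cells, and their faces walls. Wilson's measure is reflection positive for the walls: given the bonds in a pair of opposite reflection planes, the two halves are independent and mirror images in law. For an event $\cE$ which depends on the bonds of one cell, let $\cE^\circ$ be the event that all its $\mathcal N$ reflected images occur. The estimate states that, for events in distinct cells,
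\begin{equation}\label{chess}
\PP(\cE_1\cap\dots\cap\cE_m)\le\prod_i\PP(\cE_i^\circ)^{1/\mathcal N}.
\end{equation}

\subsection{The finest lattice}

This level needs separate care. The central element $e^{2\pi i/N}$ is far from $1$ inside $G$, but its Wilson action is only about $2\pi^2/N$.

\begin{lemma}\label{fine}
Let $N\ge5000/\eps_2^2$. For the measure (\ref{wil}) with large $\beta$, on a torus of even side greater than $1000$, a given plaquette is bad with probability at most $C_Ne^{-70\beta/N}$.
\end{lemma}
\proof Restricting all bonds to a ball of radius $\beta^{-1/2}$ shows that the partition function is at least $(C_N\beta^{2D})^{-1}$ per site. Use (\ref{chess}) with unit cells. Each plaquette lies in four cells, and among $m$ plaquettes at least $m/6$ have distinct lowest corners. So the probability that $|U_p-1|\ge t$ for $m$ given plaquettes is at most
\begin{equation}\label{pl}
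\big(C_N\beta^{2D}e^{-\beta t^2/8}\big)^{\lceil m/6\rceil}.
\end{equation}
With $m=1$ this shows that we may assume $|U_p-1|<\eps_2/2$ for all $p$ within distance $2000$ of the given plaquette $p_0$. There the principal logarithm is $\log U_p=F_p+2\pi iw_p/N$, with $F_p\in\g$, $|F_p|\le\eps_2$ and $w_p\in\ZZ$. It remains to bound the probability that $w_{p_0}\ne0$.

Suitable conjugates of the six faces of a cube multiply to $1$. The trace of the Campbell-Hausdorff formula then gives $dw=0$. Call two plaquettes adjacent if they lie in a common cube, and consider the component of $p_0$ in the support of $w$. If $w_p\ne0$ then $|U_p-1|\ge4/\sqrt N$. By (\ref{pl}), the component has 300 or more plaquettes with probability at most $C_N\beta^{100D}e^{-100\beta/N}$.

Otherwise the restriction of $w$ to the component is one of at most $C_N$ closed forms. Each of them is $dw'$ for an integer 1-form $w'$, since the component does not wind around the torus. The component has at least five plaquettes, because each of the four cubes containing $p_0$ contains a further one. The map $U_b\mapsto e^{-2\pi iw'_b/N}U_b$ preserves the Haar measure. It replaces $U_p$ by $e^{F_p}$ on the component and changes no other plaquette.

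Let $i\phi_a$ be the eigenvalues of $F_p$, and $\theta=2\pi w_p/N$. Since $\sum\phi_a=0$ and all angles are small, the action of $p$ decreases by
\[
\sum_a\big(\cos\phi_a-\cos(\phi_a+\theta)\big)\ge0.49\,N\theta^2-|\theta|\,\eps_2^3\ge14/N .
\]
So each of these forms occurs with probability at most $e^{-70\beta/N}$. \qed

\subsection{Fields of small curvature}

Let $\nabla_b$ be the gradient for $V_b\mapsto e^XV_b$. By (R1) and (R2), the derivatives of order at most three of a functional $f$ with respect to one bond are series whose norm $\|\cdot\|_{\eps/2,\ka/2}$ is at most $C\|f\|$.

\begin{lemma}\label{geo}
There is $c_0>0$, and for each $\gamma>0$ there is $t_0>0$, both independent of $N$, $\nu$ and the torus, such that for $t\le t_0$ and $V\in\cD(t)$ the following holds.\\
(a) $s_\nu(V)\ge c_0\sum_p|F_p|^2$.\\
(b) If $|\nabla_bs_\nu(V)|\le t^2$ for all $b$, then $\big||F_{p+e_\mu}|-|F_p|\big|\le\gamma t$ for all $p,\mu$.
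\end{lemma}
\proof Consider a sequence of counterexamples with $t\to0$, in which $N$, $\nu$ and the torus may vary. By (\ref{gnu}) we may assume $g_\nu\to g$. The symbol satisfies $\hat g(\theta)\ge c$ on the kernel of the symbol of $d$, for every $\theta$. For $\theta\ne0$ this is Lemma \ref{lin}(a), since closed forms are then exact. For $\theta=0$ it holds because $\hat g(0)=1$. Changing a path of fixed length changes its adjoint transport by $O(t)$. The signed sum of the transported curvatures of a cube is $O(t)$ times their size.

(a) Consider the matrices $\sum_x\langle F_x,\tau_{x,x+z}F_{x+z}\rangle/\sum_p|F_p|^2$, indexed by two orientations. Their entries are bounded by one, so they converge for all $z$ along a subsequence. By the two remarks above, the limit is a positive definite function of $z$ and is annihilated by $d$. By Bochner's theorem it is the Fourier transform of a positive matrix valued measure $\varrho$ of total trace one, with range in the kernel of $d$. The Schwarz inequality gives $|r_\nu(V)|\le Ct\sum|F_p|^2$. Hence $s_\nu/\sum|F_p|^2\to\frac12\int\tr(\hat g\,d\varrho)\ge c/2$, a contradiction if $c_0=c/4$.

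(b) Put the offending plaquette $p$ at the origin, and transport all curvatures to the origin. Choose a unit vector $X\in\g$ with $\langle X,\tilde F_{p+e_\mu}-\tilde F_p\rangle>\gamma t$. Along a subsequence, $\langle X,\tilde F\rangle/t$ converges pointwise to a bounded, nonconstant real 2-form $\psi$ on $\ZZ^4$ with $d\psi=0$. In $\nabla_bs_\nu$, all terms are $O(t^2)$ except those in which the derivative acts on a curvature in $\frac12\langle F,[g_\nu]F\rangle$. By dominated convergence $d^*g\psi=0$. The symbol of $(d,d^*g)$ is injective for $\theta\ne0$, so the Fourier transform of $\psi$ is supported at $0$. Then $\psi$ is a bounded polynomial and hence constant, a contradiction. \qed

We now fix $\eps_2$ so small that $t_1\le t_0$ for $\gamma=1/(18R)$. Then $8\gamma t_1<\eps_2$.

\begin{lemma}\label{force}
For $k<K$,
$\ \PP^n\big(\cG_k,\ \max_b|\nabla_bs_{K-k}(U^{(k)})|>t_1^2\big)\le C_Nn^4e^{-c\beta_k}$.
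\end{lemma}
\proof Choose $C_N$ unit vectors in $\g$ which form a $\frac12$-net of the unit sphere. By (\ref{tdef}) and (\ref{sand}) it is enough to bound, for one bond $b$ and one such vector $X$, the $\mu_k$-measure of the set
\[
\{V\in\cD(t_1):\ \langle X,\nabla_bs_{K-k}\rangle>t_1^2/2\}.
\]
Let $h$ be a small constant times $t_1^2$. The map $V_b\mapsto e^{-hX}V_b$ preserves $dV$ and sends this set into $\cD(\eps_1)$. It lowers $s_{K-k}$ by at least $ht_1^2/2-Ch^2\ge c$, and changes $E_k$ by at most $C_N$. So the measure of the set is at most $C_Ne^{-c\beta_k}$ times the total mass of $\mu_k$. That mass is at most $e^\omega$. \qed

\subsection{Comparison with a small torus}

Take cells with three bonds of level $k$ per side, so that $\mathcal N=(n/3)^4$. Let $\cE$ be an event in one cell. Fix a direction, and let $T$ be the integral operator which belongs to one layer of cells. Its kernel is a function of the bonds in the two bounding hyperplanes. It is the integral, over the other bonds of the layer, of the Boltzmann factor and the indicators of the images of $\cE$, where plaquettes in the two hyperplanes get half their action. Then
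\[
\cZ^n\PP^n(\cE^\circ)={\rm Tr}\,(TT^*)^{n/6}\le({\rm Tr}\,TT^*)^{n/6},
\]
and ${\rm Tr}\,TT^*$ is the same quantity for a torus with two cells in this direction. Doing this in all four directions and using (\ref{chess}), we obtain
\begin{equation}\label{comp}
\PP^n(\cE)\le\frac{(\cZ^6)^{1/16}}{(\cZ^n)^{81/n^4}}\ \PP^6(\cE^\circ)^{1/16}.
\end{equation}

\begin{prop}\label{large}
There is an absolute $N_0$ such that, for $N\ge N_0$ and $\beta_0$ large, the following holds for all $0\le k<K$ and $n\in6\NN$:
\begin{align}
&\PP^n(\text{some plaquette of a level}>k\text{ is bad})\le C_Nn^4e^{-70\beta_k/N},\label{L1}\\
&\PP^n(\cE)\le C_N\beta_k^{162D}\,\PP^6(\cE^\circ)^{1/16}\quad\text{for every event $\cE$ in one cell.}\label{L2}
\end{align}
\end{prop}
\proof A plaquette $p$ of level $k$ lies in a unit cube of that level. Take the concentric cube of side three as a cell. Let $\cE_p$ be the event that $p$ is bad, that all plaquettes of the levels $k<j<K$ with their corners in the open cell are good, and that all plaquettes of level $K$ in the closed cell are good. A plaquette of level $j$ depends only on the finest bonds within half a spacing of level $j$ from it, in each coordinate. So $\cE_p$ is an event in the cell.

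We prove by descending induction on $k$ that
\begin{equation}\label{ind}
\PP^n(\cE_p)\le e^{-70\beta_k/N}\qquad\text{for all }n\in6\NN,
\end{equation}
and obtain (\ref{L1}), (\ref{L2}) on the way. Assume (\ref{ind}) for the levels $k<j<K$. If there is a bad plaquette of a level $>k$, choose one, $p'$, of the finest such level. Either this level is $K$, or $\cE_{p'}$ occurs. Lemma \ref{fine}, (\ref{ind}) and (\ref{ent}) give (\ref{L1}).

In particular $\PP^6(\cG_k)\ge\frac12$. By (\ref{tdef}), (\ref{sand}) and Lemma \ref{geo}(a), this implies the first of the bounds
\begin{equation}\label{Z}
\cZ^6\le C_Ne^{-6^4c_k},\qquad\cZ^n\ge e^{-c_kn^4}\big(C_N\beta_k^{2D}\big)^{-n^4}.
\end{equation}
The second follows from the right inequality in (\ref{sand}), on restricting all $V_b$ to a ball of radius $\beta_k^{-1/2}$. In (\ref{comp}) the constant $c_k$ cancels, and (\ref{L2}) follows.

It remains to bound $\PP^6(\cE_p^\circ)$. If $\cG_k$ holds and $p$ is bad, then $s_{K-k}(U^{(k)})\ge c_0\eps_2^2$ by Lemma \ref{geo}(a). By (\ref{sand}) and (\ref{Z}), this has probability at most $C_N\beta_k^{C_N}e^{-c_0\eps_2^2\beta_k}$.

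Suppose that $\cE_p^\circ$ holds and $\cG_k$ fails. Let $j>k$ be the finest level with $U^{(j)}\notin\cD(2\eps_2)$. All plaquettes of level $K$ are good, so $j<K$. Then $\cG_j$ holds, $U^{(j)}\in\cD(t_1)$, and some plaquette of level $j$ has $|F|>2\eps_2$. At most eight unit translations move it to a plaquette with no corner on a wall, and that one has $|F|\le\eps_2$. Since $8\gamma t_1<\eps_2$, Lemma \ref{geo}(b) shows that the event of Lemma \ref{force} occurs at level $j$.

Thus there is a constant $c_1\in(0,1]$, \emph{independent of $N$}, such that
\[
\PP^6(\cE_p^\circ)\le C_N\beta_k^{C_N}e^{-c_1\beta_k}+C_N\sum_{k<j<K}L^{4(j-k)}e^{-c_1\beta_j}.
\]
Let $N_0=\max(1400/c_1,\,5000/\eps_2^2)$. For $N\ge N_0$, (\ref{ent}) and (\ref{L2}) give $\PP^n(\cE_p)\le C_N\beta_k^{C_N}e^{-c_1\beta_k/16}$. The constants do not depend on $k$, and $c_1/16>70/N$. So (\ref{ind}) holds if $\beta_0$ is large. \qed

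\section{Removal of the cutoffs}

\subsection{The continuum limit and the infinite volume limit}

Fix $N\ge N_0$, a large $\beta_0$ and a finite $\ell$. At level $k$ the torus has side $n=\ell L^k$. By (\ref{L1}) and (\ref{ent}), a bad plaquette of a level $>k$ occurs with probability at most $C_N\ell^4L^{-k}$. So by (\ref{sand}) the total variation distance between the law of $U^{(k)}$ and the probability measure
\begin{equation}\label{gibbs}
\bar\mu_k={\rm const}\cdot1_{\cD(\eps_1)}\,e^{-\beta_ks_{K-k}-E_k}\,dV
\end{equation}
tends to zero as $k\to\infty$, uniformly in $K>k$. For fixed $k$, the exponent in (\ref{gibbs}) converges uniformly as $K\to\infty$, by Propositions \ref{cl} and \ref{flow}. Any coarser field is a function of $U^{(k)}$. Taking first $k$ and then $K$ large, we see that its laws form a Cauchy sequence in total variation. This proves (i).

The invariances and reflection positivity hold for $\PP_{K,\ell}$ with $K$ large. Here we use that a block variable whose bond lies in an open half torus depends only on finest bonds in that half. These properties are closed under weak limits. The bound (\ref{L2}) with $k=0$ and the inclusion $\cE^\circ\subset\cE$ give (\ref{lac}) for the lattice measures, with $\Theta=C_N\beta_0^{162D}$. By (i) and the portmanteau theorem it passes to the limits for open cylinder sets. By increasing unions and outer regularity it then holds for all events in the cube. This proves (ii).

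\subsection{Asymptotic freedom}

First let $\ell=6$. We take $K=\infty$, so that $S=\beta s_*+E_k$ with $\beta=\beta_k$, and let $k\to\infty$. We may replace the law of $U^{(k)}$ by $\bar\mu_k$. Under $\bar\mu_k$ the probability of $\cD(\eps_2)$ tends to one.

\emph{A moment bound.} Let $O$ be the set of fields with all bonds in a ball of radius $\beta^{-1/2}$ about $1$. For $V\in O$, the gauge transformations which keep $V$ in $O$ have Haar measure at most $(C_N\beta^{-D/2})^{n^4-1}$, as one sees along a spanning tree. By Fubini's theorem, the gauge orbit of $O$ has measure at least $(C_N\beta^{D/2})^{-3n^4-1}$. On it $|S|\le C_Nn^4$. On the other hand, the plaquettes containing the direction 4, with one layer omitted, are independent under $dV$. Therefore
\[
\int_{\cD(\eps_2)}e^{-c_0\beta\sum|F_p|^2/2}\,dV\le(C_N\beta^{-D/2})^{3n^4-3n^3}.
\]
Since $\log\beta=o(n)$, Lemma \ref{geo}(a) and Markov's inequality show that $\beta\sum|F_p|^2\le C_Nn^4$ with probability tending to one. This event is translation invariant. On it, each $\beta|F_p|^2$ has expectation at most $C_N$.

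\emph{The limit field.} Let $\phi$ be a limit in law, along a subsequence, of the 2-forms $\sqrt\beta\,\tilde F$, transported to the origin. It satisfies $d\phi=0$ and $\EE|\phi_p|^2\le C_N$. It is stationary. Indeed, in the limit a change of base point conjugates all components by a common element, and by gauge invariance the law is invariant under conjugation.

Let $A$ be a $\g$-valued 1-form supported on one bond $b$. Multiply $V_b$ on the left by $\exp(\beta^{-1/2}A_b)$, after transporting $A_b$ from the origin along a path which avoids $b$. This preserves $dV$. Up to errors which vanish in probability, it adds $dA$ to $\sqrt\beta\,\tilde F$, and it adds $\langle dA,g_*\sqrt\beta\,\tilde F\rangle+q_*(A)$ to $S$. By Fatou's lemma,
\[
\EE\,f(\phi+dA)\,e^{-\langle dA,g_*\phi\rangle-q_*(A)}\le\EE f(\phi)\qquad(f\ge0).
\]
By composition this holds for all finitely supported $A$. Using $-A$ as well, we get equality. With $f=1$ we find that $d^*g_*\phi$ is a centred Gaussian field with covariance $d^*g_*d$.

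The block field $j$ levels coarser, multiplied by $\sqrt\beta$, converges to the $j$-fold linear block average of $\phi$. It obeys the same moment bound, since $\beta_{k-j}/\beta_k\to1$. Block averaging multiplies the translation invariant part of $\phi$ by $L^{2j}$. This part therefore vanishes, and the spectral measure of $\phi$ has no atom at $0$. The symbol of $(d,d^*g_*)$ is injective elsewhere. So $\phi$ is an $L^2$ limit of linear functions of $d^*g_*\phi$, and it is the curvature of the Gaussian field with action $q_*$. By (\ref{psi}) in Appendix A, the spectral density of $\phi_{12}$ is $|\partial_1'|^2/\psi_2+|\partial'_2|^2/\psi_1$. Its integral is $\sigma^2$. Since $\beta_k/k\to b_*$, this proves (iii) for $\ell=6$.

\emph{Other volumes.} Let $f$ be a bounded continuous function of a matrix, invariant under conjugation by $G$. Let $f_k$ be the average of $f(\sqrt{\beta_k}(U_p^{(k)}-1))$ over the plaquettes of one orientation with $x_p\in[1,2)^4$. The field $\phi$ is Gaussian and has a spectral density, so it is ergodic. Cut the average into boxes with a fixed large number of sites and use translation invariance. This shows that $f_k$ converges in $\PP_6$-probability to $\EE f(\phi_p)$. By (\ref{lac}) the same holds under $\PP_\ell$ for every $\ell\le\infty$. By translation invariance the expectation of each term converges to this value. The law of $U_p^{(k)}$ is invariant under conjugation, so (iii) follows. The proof of the Theorem is complete. \qed

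\subsection*{Appendix A}

We prove Lemma \ref{lin}. The notation introduced in each appendix is local to it. The iterate $Q^\nu$ is the average $Q$ with block size $M=L^\nu$. Rescale the finest lattice to spacing $1/M$. For $\theta\in[-\pi,\pi]^4$, $\theta\ne0$, take
\[
A'=a'e^{i\theta y},\qquad A=M^{-1}\sum_la(\theta_l)e^{i\theta_lx},\qquad\theta_l=\theta+2\pi l,\quad|l_\mu|<M/2 .
\]
Put $\partial_\mu(\theta)=M(e^{i\theta_\mu/M}-1)$, $\partial'_\mu(\theta)=e^{i\theta_\mu}-1$, and
\[
v_\mu=\frac{\partial_\mu'}{\partial_\mu},\qquad u=\prod_\mu\frac{\sin(\theta_\mu/2)}{M\sin(\theta_\mu/2M)},\qquad\Lambda=\sum_\mu|\partial_\mu|^2 .
\]
The constraint is $\sum_l(uv_\mu a_\mu)(\theta_l)=a'_\mu$. The action per unit volume is $\frac12\sum_l\min_{\omega_l}\Lambda|a-\partial\omega_l|^2$. Minimizing first at fixed $\omega_l$ gives, as in [B1],
\begin{equation}\label{psi}
q_\nu=\min_\omega\tfrac12\sum_\mu\psi_\mu|a'_\mu-\partial'_\mu\omega|^2,\qquad\frac1{\psi_\mu}=\sum_l\frac{|uv_\mu|^2}{\Lambda}(\theta_l).
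\end{equation}
By Lagrange's identity $\Omega_\nu$ is diagonal, with entries $\psi_\mu\psi_{\mu'}/\sum_\rho\psi_\rho|\partial'_\rho|^2$. Up to a gauge transformation the minimizer is $a_\mu=\overline{uv_\mu}\,\Lambda^{-1}j_\mu$, where $j=d^*\Omega_\nu da'$.

We continue all expressions analytically in $\theta$, reading $\bar f(\theta)$ as $f(-\theta)$. In a complex neighbourhood of $[-\pi,\pi]^4$ which does not depend on $M$,
\[
|u(\theta_l)|\le C\prod_\mu(1+|l_\mu|)^{-1},\quad|v_\mu(\theta_l)|\le C,\quad|\partial(\theta_l)|\le C(1+|l|),\quad|\Lambda(\theta_l)|\ge c|l|^2 .
\]
For $l=0$, both $u$ and $v_\mu$ are bounded away from zero. Hence $\psi_\mu=\Lambda(\theta)\chi_\mu$, where $\chi_\mu=(|uv_\mu|^2+\Lambda R_\mu)^{-1}$ and $R_\mu$ is the sum over $l\ne0$ in (\ref{psi}). The function $\chi_\mu|\partial'_\mu|^2-|\partial_\mu|^2/u^2$ is $\Lambda$ times a bounded analytic function. Summing over $\mu$ gives $\sum\chi_\mu|\partial_\mu'|^2=\Lambda\chi$, with $\chi$ bounded and analytic. For real $\theta$, both $\chi_\mu$ and $\chi$ lie between $c$ and $C$. The entries of $\Omega_\nu$ are $\chi_\mu\chi_{\mu'}/\chi$, which proves (a).

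The rescaled curvature of the minimizer is $f(x)=\sum_lf(\theta_l)e^{i\theta_lx}$, with $f=\partial\wedge a$. For $l\ne0$ the coefficients are analytic, and
\[
|f(\theta_l)|\le C|j|\,|l|^{-1}\prod_\mu(1+|l_\mu|)^{-1}.
\]
This remains summable after multiplication by $|l|^{1/2}$. The coefficient with $l=0$ is analytic and bounded as well, because $\sum_l(uv_\mu v_{\mu'}f_{\mu\mu'})(\theta_l)=(da')_{\mu\mu'}$. So for $x$ in a bounded region, $f(x)$ is bounded and H\"older continuous of exponent $\frac12$, uniformly in $M$ and in complex $\theta$. It is periodic in $\theta$, since the curvature of the minimizer is unique. Shifting the contour shows that the kernel of $A'\mapsto f(x)$ and its H\"older quotients decay exponentially.

Now take $M=L^{\nu+1}$. The minimizer for one step is $Q^\nu$ applied to the full minimizer. Its curvature at $p$ is $L^{-2}$ times an average of $f$ near $x_p/L$, and neighbouring averages are shifted by $1/L$. This gives the bounds in (b) for kernels acting on $A'$. These kernels annihilate gradients. We may therefore replace $A'$ by $h\,dA'$, where $h$ is the homotopy operator of Appendix B centred at $\pi(x_p)$. This defines $H_\nu$ and $H_\nu^\mu$, with bounds of the same form.

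As $\theta\to0$ we have $j=O(|\theta|^2|a'|)$, so $f(x)=da'+O(|\theta|^2|a'|)$. Differentiating at $\theta=0$ gives the statement on constant forms. Part (c) follows by dominated convergence in the sums over $l$. \qed

\subsection*{Appendix B}

We prove Lemma \ref{nf}, with the root at $0$.

(a) Take the smallest box containing the graph of the monomial. Shrink it to $\{0\}$ by pushing in one face at a time, one direction after the other. This takes at most $|m|$ steps. Let $\varpi$ be the map of sites for one step, and let $u(x)$ be the transport along the bond from $\varpi x$ to $x$, with $u(x)=1$ if $\varpi x=x$. On the box, the gauge transform of $U$ by $u$ is $e^Z\varpi^*U$. Here $Z_b=0$ unless $b$ lies in the face, and in that case $\pm Z_b$ is the transported curvature of the plaquette swept out by $b$. By covariance
\[
T(U)[X_1,\dots,X_j]=T(e^Z\varpi^*U)[\Ad u\,X_1,\dots,\Ad u\,X_j].
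\]
By (R2) we may drop $Z$, at the cost of a series with at least one more curvature argument. The coefficient $T\circ\varpi^*$ has no greater length and no greater supremum than $T$, and we repeat the step with it. At the end we reach $T(1)$, and each argument has been transported along a staircase of length at most $|m|$. The remainders have total weight at most $|m|e^{(2\ka+C\eps)|m|}$ times that of the monomial. This proves (a).

(b) By induction it is enough to take a series of degree $\ge j$, $j\le2$, whose Taylor term of order $j$ vanishes, and to raise its degree. By (a), its part of degree $j$ equals $P(\tilde F,\tilde\zeta)$ up to higher degree. Here $P$ is a homogeneous polynomial with constant, exponentially decaying coefficients. The hypothesis says that $P(dA,\zeta)=0$ for all $A,\zeta$. For $j=0$ we are done.

Let $h$ be the homotopy operator of the axial gauge, which sums a form over the cells swept out when the lattice is contracted to $0$ as in (a). It satisfies $dh+hd=1$ on forms of positive degree. The value of $h\omega$ at distance $r$ from $0$ is a signed sum of at most $C(1+r)$ values of $\omega$, taken within distance $r+C$ of $0$. Since $P(dh\tilde F,\tilde\zeta)=0$,
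\[
P(\tilde F,\tilde\zeta)=P(dh\tilde F+hd\tilde F,\tilde\zeta)-P(dh\tilde F,\tilde\zeta),
\]
and every term on the right contains a factor $d\tilde F$.

For each cube, the Campbell-Hausdorff formula shows that a signed sum of its six curvatures, transported inside the cube, is a series of degree $\ge2$. Transport this identity to $0$ and apply (a) to the six terms. It follows that $d\tilde F$ is a series of degree $\ge2$. In all these operations lengths grow by an absolute factor, and weights by a polynomial in the length. Both losses are absorbed in passing from $C_0\ka$ to $\ka$.

(c) Apply (a) to the degrees $0,1,2$ in turn. Degree zero gives a constant. Degree one gives an invariant linear form on $\g$, which vanishes. In degree two, first move the root to the first argument. An invariant bilinear form on $\g$ is a multiple of the scalar product, so we obtain multiples of $\langle F_p,\tilde F_{p'}\rangle$. By (a) again we may replace the transport by $\tau$. Only the symmetric part of the resulting kernel contributes to the functional. \qed

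\subsection*{Appendix C}

We show that $\lim b_\nu$ is given by (\ref{bstar}). The proof reduces this to the familiar computation with Landau levels [N]. All objects are taken at $\nu=*$.

Let $Y=i\,{\rm diag}(1,-1,0,\dots,0)$. The eigenvalues $iq$ of $\ad Y$ satisfy $\sum q^2=4N$. Put $f=2\pi/n^2$. Let $U$ be an abelian field with period $Ln$ in the directions $1,2$, trivial and constant in the directions $3,4$, and with constant curvature $F_{12}=fY/L^2$. Then $V=\Bl U$ is a field of the same kind with $F_{12}=fY$, so that $\frac12|F_{12}|^2=f^2$.

Both fields are critical points of $s_*$. Indeed, the gradient is a diagonal matrix by gauge covariance. It is translation invariant and odd under $x\to-x$, so it vanishes. Hence $U$ is $U_*(V,0)$ up to gauge. We have to show that the coefficient of $f^2$ in $J_*(V,0)$ per site is $-b_*$. The argument applies equally to all six planes, so the average over the hypercubic group does not change the result.

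\emph{A determinant identity.} Let $\mathsf S,\mathsf S'$ be the Hessians of $s_*$ at $U$ and $V$. In this appendix $d,d'$ are the covariant derivatives on 0-forms, so that $\mathsf Sd=0$ and $\mathsf S'd'=0$. Let $\mathsf J$ be the derivative of the map from $V$, $\xi$ and a gauge transformation trivial at the block centres to the fine field. By Proposition \ref{cl}(a) and gauge covariance,
\[
\mathsf J^*\mathsf S\mathsf J=\mathsf S'\oplus1\oplus0,\qquad d(\pi^*\omega'+\omega)=\mathsf J(d'\omega',0,\omega).
\]
Take the Fourier transform in the coarse directions $3,4$, with momentum $\rho$. For $\rho\ne0$ and large $n$ define
\[
\gamma(\rho,f)=n^{-2}\big(\tfrac12\log\det(\mathsf S'+d'd'^*)-\log\det d'^*d'\big).
\]
We shall see below that both operators are positive.

If $\mathsf G$ is a linear gauge condition with $\mathsf Gd$ invertible, then $\det(\mathsf S+\mathsf G^*\mathsf G)/|\det\mathsf Gd|^2$ does not depend on $\mathsf G$. To see this, use a basis adapted to ${\rm im}\,d\oplus\ker\mathsf G$. Compare $\mathsf G=d^*$ with the condition defined by $\mathsf G\mathsf J(A',\xi,\omega)=(d'^*A',\omega)$. This gives
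\begin{equation}\label{det}
-n^{-2}\log|\det\mathsf J(\rho)|=L^2\sum_{l\in\{0,\dots,L-1\}^2}\gamma\Big(\frac{\rho+2\pi l}L,\frac f{L^2}\Big)-\gamma(\rho,f).
\end{equation}

The left side factorizes as in Step 5 of Proposition \ref{cl}. In the traces there, include the entries displaced by $z$ in the $34$-plane, with a factor $e^{i\rho z}$ and closed up by $\tau$, which is trivial in this plane. The real part is a functional whose norm is bounded uniformly in $\rho$. Its value per site at $V$ is the left side of (\ref{det}), up to a constant and $O(e^{-\ka n})$. Its average over $\rho$ is $J_*(\cdot,0)$. By Lemma \ref{nf}(c), its coefficient of $f^2$ is bounded uniformly in $\rho$.

We show below that $\gamma=\gamma_0+f\gamma_1+f^2\gamma_2+O(f^3)$, locally uniformly in $\rho\ne0$. Take the coefficient of $f^2$ in (\ref{det}) and integrate over $|\rho|>\eta$. The powers of $L$ cancel, and the small discs around the points $2\pi l/L\ne0$ contribute $O(\eta^2)$. Hence
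\begin{equation}\label{ann}
-\lim_\nu b_\nu=\lim_{\eta\to0}\int_{\eta/L<|\rho|<\eta}\gamma_2(\rho)\,\frac{d^2\rho}{(2\pi)^2}.
\end{equation}

\emph{The expansion in $f$.} Restrict to an eigenspace of $\ad Y$, and refer 1-forms to the midpoints of the bonds. Each of the operators $\mathsf S'+d'd'^*$ and $d'^*d'$ is then a sum of covariant translations along straight lines. It has a symbol $\mathsf M(\theta,f)$, $\theta=(\theta_1,\theta_2,\rho)$. Symbols multiply by the Moyal product in $(\theta_1,\theta_2)$, with parameter $qf$. The symbol is smooth in $(\theta,f)$, because a monomial of length $|m|$ produces only phases $e^{ifa}$ with $|a|\le C(1+|m|)^2$.

At $f=0$ the symbol is positive for $\theta\ne0$, and equals $|\theta|^2+O(|\theta|^3)$ by (\ref{gnu}). In the identity $\mathsf S'd'=0$, take the terms of first order in $f$ and first order in $\theta$. They determine $\partial_f\mathsf S'(0,0)$ from the quadratic Taylor term $|\theta|^2-\theta\otimes\theta$ of $\mathsf S'(\theta,0)$. The same identity holds in the continuum. Therefore $\mathsf M$ has the same terms of order $\theta^2$ and of order $f$ as its continuum counterpart. On 0-forms this is the magnetic Laplacian. On 1-forms it is the magnetic Laplacian plus a constant matrix with eigenvalues $0,0,\pm2qf$.

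For fixed $\rho\ne0$, the Moyal parametrix inverts $\mathsf M+t$ for all $t\ge0$ and small $f$. So the operator is positive. Its resolvent has the symbol $G_0+fG_1+f^2G_2+O(f^3)$, where $G_0=(\mathsf M(\theta,0)+t)^{-1}$, and the other terms are $O(t^{-2})$ for large $t$. The trace per site on the torus differs from the integral of the symbol by less than any power of $f$. Integrating over $t$ gives the expansion of $\gamma$.

Give a $\theta$-derivative the order one and an $f$-derivative the order two. Then $G_2$ is a universal sum of products of $j$ derivatives of $\mathsf M$, of total order four, and $j+1$ factors $G_0$. For $|\theta|^2+t\le1$ it is therefore $O((|\theta|^2+t)^{-3})$, and it differs from its continuum value by $O((|\theta|^2+t)^{-5/2})$. Integrating over $\theta_1,\theta_2,t$, we find that $\gamma_2(\rho)$ equals its continuum value up to $O(|\rho|^{-1})$.

By the heat kernel of the Landau levels, the continuum value is the coefficient of $f^2$ in
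\[
-\frac12\sum_q\int_0^\infty\frac{ds}s\,\frac{e^{-s|\rho|^2}}{4\pi s}\,\frac{qfs}{\sinh qfs}\,\big(2+2\cosh2qfs-2\big),
\]
where the expansion is taken under the integral. The last two factors give $2+\frac{11}3(qfs)^2+\dots$. Thus
\[
\gamma_2(\rho)=-\frac{11N}{6\pi|\rho|^2}+O(|\rho|^{-1}),
\]
and (\ref{ann}) gives $\lim b_\nu=\frac{11N}{12\pi^2}\log L$. \qed

\bigskip
\noindent{\bf References}

\begin{itemize}
\item[{[B1]}] T. Ba{\l}aban, Propagators and renormalization transformations for lattice gauge theories I, Commun. Math. Phys. {\bf 95}, 17--40 (1984).
\item[{[B2]}] T. Ba{\l}aban, Averaging operations for lattice gauge theories, Commun. Math. Phys. {\bf 98}, 17--51 (1985).
\item[{[B3]}] T. Ba{\l}aban, Renormalization group approach to lattice gauge field theories I, II, Commun. Math. Phys. {\bf 109}, 249--301 (1987); {\bf 116}, 1--22 (1988).
\item[{[B4]}] T. Ba{\l}aban, Large field renormalization I, II, Commun. Math. Phys. {\bf 122}, 175--202 and 355--392 (1989).
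\item[{[BCHZ]}] B. Bringmann, S. Cao, M. Hairer, W. Zhao, Construction of the 2D non-Abelian Yang-Mills-Higgs measure via stochastic quantisation, arXiv:2611.03640.
\item[{[Bi]}] M. Biskup, Reflection positivity and phase transitions in lattice spin models, arXiv:math-ph/0610025.
\item[{[DTS]}] W. Dybalski, Y. Tanimoto, A. Stottmeister, Towards an understanding of the Yang-Mills Existence and Mass Gap problem, arXiv:2612.00046.
\item[{[EGK]}] A.N. Efremov, R. Guida, Ch. Kopper, Renormalization of SU(2) Yang-Mills theory with flow equations, J. Math. Phys. {\bf 58}, 093503 (2017).
\item[{[F]}] P. Federbush, A phase cell approach to Yang-Mills theory I, Commun. Math. Phys. {\bf 107}, 319--329 (1986).
\item[{[FaS]}] M. Faizal, A. Shabir, Reflection-positive construction of a four-dimensional SU(N) Yang-Mills theory with mass gap and confinement, arXiv:2606.19362.
\item[{[FHH]}] M.B. Fr\"ob, J. Holland, S. Hollands, All-order bounds for correlation functions of gauge-invariant operators in Yang-Mills theory, J. Math. Phys. {\bf 57}, 122301 (2016).
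\item[{[FILS]}] J. Fr\"ohlich, R. Israel, E.H. Lieb, B. Simon, Phase transitions and reflection positivity I, Commun. Math. Phys. {\bf 62}, 1--34 (1978).
\item[{[GK]}] K. Gaw\c{e}dzki, A. Kupiainen, Massless lattice $\phi^4_4$ theory: rigorous control of a renormalizable asymptotically free model, Commun. Math. Phys. {\bf 99}, 197--252 (1985).
\item[{[GKLSW]}] M. G\"ockeler, A.S. Kronfeld, M.L. Laursen, G. Schierholz, U.-J. Wiese, Can the topological susceptibility be calculated from SU(N) lattice gauge theories?, Phys. Lett. {\bf B233}, 192 (1989).
\item[{[GW]}] D.J. Gross, F. Wilczek, Ultraviolet behavior of non-abelian gauge theories, Phys. Rev. Lett. {\bf 30}, 1343--1346 (1973).
\item[{[JW]}] A. Jaffe, E. Witten, Quantum Yang-Mills theory, in: The Millennium Prize Problems, Clay Mathematics Institute 2006.
\item[{[KM]}] Ch. Kopper, V.F. M\"uller, Renormalization of spontaneously broken SU(2) Yang-Mills theory with flow equations, Rev. Math. Phys. {\bf 21}, 781--820 (2009).
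\item[{[KP]}] R. Koteck\'y, D. Preiss, Cluster expansion for abstract polymer models, Commun. Math. Phys. {\bf 103}, 491--498 (1986).
\item[{[L]}] M. L\"uscher, Does the topological susceptibility in lattice sigma models scale according to the perturbative renormalization group?, Nucl. Phys. {\bf B200}, 61--70 (1982).
\item[{[MRS]}] J. Magnen, V. Rivasseau, R. S\'en\'eor, Construction of $YM_4$ with an infrared cutoff, Commun. Math. Phys. {\bf 155}, 325--383 (1993).
\item[{[N]}] N.K. Nielsen, Asymptotic freedom as a spin effect, Am. J. Phys. {\bf 49}, 1171--1178 (1981).
\item[{[P]}] H.D. Politzer, Reliable perturbative results for strong interactions?, Phys. Rev. Lett. {\bf 30}, 1346--1349 (1973).
\item[{[SS]}] E. Seiler, B. Simon, Nelson's symmetry and all that in the Yukawa$_2$ and $(\phi^4)_3$ field theories, Ann. Phys. {\bf 97}, 470--518 (1976).
\item[{[W]}] K.G. Wilson, Confinement of quarks, Phys. Rev. {\bf D10}, 2445--2459 (1974).
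\end{itemize}

\end{document}
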